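\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{Tr}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}

\begin{document}

\title[Continuity of the conductivity measure at zero frequency]{Log-H\"older continuity of the conductivity measure at zero frequency, for arbitrary bounded disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
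We study the Anderson model on $\Z^d$ with any bounded non-constant single site distribution, the Bernoulli case included. In every dimension and at every disorder, the conductivity measure is shown to be log-H\"older continuous at zero frequency, and the mean square displacement to be $O(t^2(\log t)^{-2/9})$. On a wire, the proportion of Lyapunov exponents below $h$ is $O(\abs{\log h}^{-1/9})$ on average over the energy, uniformly in the cross section. In place of Kotani's trick we use an inequality for rank one perturbations which involves only two values of the coupling.
\end{abstract}

\maketitle

\section{Introduction}

Let $\nu$ be a compactly supported probability measure on $\R$ which is not a point mass. The Anderson model with single site distribution $\nu$ is the operator
\begin{equation}\label{eq_H}
(H\psi)(x)=\sum_{\abs{y-x}=1}\psi(y)+V_x\psi(x),\qquad \psi\in\ell^2(\Z^d),
\end{equation}
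where the $V_x$ are independent with law $\nu$. A change of one $V_x$ is a rank one perturbation. If $\nu$ has a density, Kotani's trick \cite{Kot,SW} shows that an average over this variable alone makes the spectral measure of $\delta_x$ absolutely continuous.

Marx \cite{Marx} proved that weaker continuity properties of $\nu$, measured by Hausdorff measures, are also passed on to the average. Li, Pham, Pham and Shen \cite{LPPS} obtained absolute continuity for Jacobi operators by averaging over several sites with Frostman laws of large enough dimension. When $\nu$ consists of two atoms there is no continuity to pass on. Even so, the average over all sites, which is the density of states, is log-H\"older continuous by the theorem of Craig and Simon \cite{CS}.

Transport is governed by an averaged spectral measure that involves two energies. Let $X$ be multiplication by the coordinate $x_1$ and put $J=[X,H]$. The conductivity measure $\sigma$ is defined by
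\begin{equation}\label{eq_sigma}
\int e^{i\omega t}\,\ud\sigma(\omega)=\E\,\langle J\delta_0,e^{itH}Je^{-itH}\delta_0\rangle .
\end{equation}
The frequency $\omega$ is a difference of two energies. Up to normalization, $\sigma$ is the measure of \cite{KLM} integrated over the Fermi energy. Its mass near $\omega=0$ determines how fast wave packets spread. Periodic potentials give ballistic motion \cite{AK}, hence an atom at zero. So, unlike the Craig--Simon bound, continuity of $\sigma$ has to come from randomness. Our main result says that any amount of randomness gives a logarithmic modulus at zero.

\begin{theorem}\label{thm_main}
Let $d\geq1$ and let $\nu$ be as above. There is $C=C(d,\nu)$ such that, for $0<\eta\leq\frac12$ and $t\geq2$,
\begin{align}
\sigma([-\eta,\eta])&\leq C\,\bigl(\log\tfrac1\eta\bigr)^{-2/9},\label{eq_main1}\\
\E\sum_{x\in\Z^d}\abs{x}^2\,\abs{\langle\delta_x,e^{-itH}\delta_0\rangle}^2&\leq C\,t^2(\log t)^{-2/9}.\label{eq_main2}
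\end{align}
\end{theorem}

There is no energy cutoff and no assumption on the spectral type. We prove a more general statement, Theorem \ref{thm_graph}, for independent potentials on arbitrary finite graphs of bounded degree. Its uniformity has a consequence for wires. For a finite set $Q\subset\Z^{d-1}$ with $W$ points, let $\gamma_1(E)\geq\dots\geq\gamma_W(E)\geq0$ be the non-negative Lyapunov exponents of the restriction of $H$ to $\Z\times Q$.

\begin{theorem}\label{thm_lyap}
There is $C=C(d,\nu)$ such that, for every $Q$ and $0<h\leq\frac12$,
\[
\int_\R\frac{\#\{j:\gamma_j(E)\leq h\}}{W}\,\frac{\ud E}{1+E^2}\leq C\,\bigl(\log\tfrac1h\bigr)^{-1/9}.
\]
\end{theorem}

We now compare these results with earlier work. Simon \cite{Sim} showed that pure point spectrum implies a mean square displacement $o(t^2)$. By \cite{DJLS}, it implies no rate. Stronger bounds follow from dynamical localization, which for Bernoulli potentials is known near the spectral edge in every dimension; see \cite{LLZ} and its references. For the uniform distribution, pure point spectrum in $d=2$ and absolutely continuous spectrum at weak disorder in $d\geq3$ were recently obtained in \cite{OA2,OA3}. At weak disorder, diffusion is known up to times that depend on the coupling \cite{ESY}. The preprint \cite{QD} treats fixed weak uniform disorder in $d=3$, in an energy window. On a regular tree, by contrast, weak disorder leaves the motion ballistic \cite{Kl}. We know of no earlier rate on $\Z^d$, $d\geq2$, that covers all energies and all $\nu$.

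On a fixed strip, positivity of the Lyapunov exponents goes back to Goldsheid and Margulis \cite{GM}. For $\nu$ with a bounded density, lower bounds that depend on the width were given in \cite{Bo,BGV}. Theorem \ref{thm_lyap} is uniform in the width.

The expected bound in \eqref{eq_main2} is $Ct$. We do not reach it, nor any power saving, and we do not claim that the exponent $2/9$ is optimal.

The proof rests on the following idea. Nearly ballistic motion means that a part of $J$ is nearly conserved. As a function of the potential, this part splits into components of degree $k=0,1,2,\dots$. If the components of degree about $k$ were very small, the part of lower degree could not react to the change of one $V_x$. Time reversal symmetry forbids this when a current flows. So every dyadic range of degrees, up to a power of $t$, carries a definite weight, while the total weight is bounded. Treating the potential as a Hilbert space variable is familiar from Markovian potentials \cite{KS}, and decomposition of currents by degree from exclusion processes \cite{LY}.

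Sec.~\ref{sec_rank} contains the inequalities for rank one perturbations. In Sec.~\ref{sec_av} we average the current over time and over the potential. Sec.~\ref{sec_cut} handles the sites at which the Borel transform is large. Theorems \ref{thm_main} and \ref{thm_lyap} are proved in Secs.~\ref{sec_main} and \ref{sec_lyap}.

\section{Borel transforms \& rank one perturbations}\label{sec_rank}

In this section $H$ is any real symmetric matrix indexed by a finite set $\Lambda$. We write $\norm{\cdot}$ for vector and operator norms, $\norm{\cdot}_2$ for the Hilbert--Schmidt norm and $\top$ for the transpose. For $z=E+i\epsilon$ with $\epsilon>0$, put
\[
G=(H-z)^{-1},\qquad g_x=G\delta_x,\qquad p_x=\epsilon\norm{g_x}^2=\im G_{xx}.
\]
Thus $G_{xx}$ and $p_x$ are the Borel and Poisson transforms of the spectral measure of $\delta_x$. We have $G^\top=G$ and $\norm{\epsilon G}\leq1$, and the matrix $G^*G=GG^*$ is real. The spectral theorem gives $\int\epsilon G^*G\,\ud E=\pi$. Hence, for every matrix $Y$,
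\begin{equation}\label{eq_int}
\int p_x\,\ud E=\pi,\qquad\int\norm{GY}_2^2\,\ud E=\int\norm{YG}_2^2\,\ud E=\frac\pi\epsilon\norm{Y}_2^2,
\end{equation}
and the same holds with $G^*$ in place of $G$. By the weak type inequality for Borel transforms of probability measures \cite{Lo}, there is an absolute constant $C_0$ with
\begin{equation}\label{eq_weak}
\abs{\{E:\abs{G_{xx}}>\tau\}}\leq C_0/\tau\qquad(\tau,\epsilon>0).
\end{equation}

\begin{lemma}\label{lem_comm}
For every matrix $Y$,
\[
\norm{\epsilon G[H,Y]G^*}\leq4\norm{Y},\qquad
\int\norm{\epsilon G[H,Y]G^*}_2^2\,\ud E\leq16\pi\epsilon\norm{Y}_2^2 .
\]
\end{lemma}

\begin{proof}
Since $[H,Y]=(H-z)Y-Y(H-\bar z)+2i\epsilon Y$,
\[
\epsilon G[H,Y]G^*=\epsilon YG^*-\epsilon GY+2i\epsilon^2GYG^*.
\]
Now use $\norm{\epsilon G}\leq1$ and \eqref{eq_int}.
\end{proof}

Fix $x\in\Lambda$ and $\lambda\in\R$. Let $P=\delta_x\delta_x^\top$ and $H'=H+\lambda P$, and define $G'$, $g'_x$, $p'_x$ from $H'$. For a real antisymmetric matrix $B$ put
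\begin{equation}\label{eq_defs}
R=[H,B],\qquad q_x=\epsilon\norm{Bg_x}^2,\qquad m'_x=\epsilon\norm{G'B\delta_x}^2 .
\end{equation}
The next proposition is our substitute for spectral averaging. It gives a lower bound on how much $B$ has to change in order to remain nearly conserved after the perturbation.

\begin{prop}\label{prop_two}
Let $B$ be real antisymmetric, let $B'$ be any matrix, and put $R'=[H',B']$. Then
\[
\lambda^2\int p'_x\,m'_x\,\ud E\leq16\pi\epsilon\norm{B'-B}_2^2+\frac\pi\epsilon\norm{R'-R}_2^2 .
\]
\end{prop}

\begin{proof}
Let $b=B\delta_x$, a real vector. Antisymmetry gives $[P,B]=-(\delta_xb^*+b\,\delta_x^*)$. With $w=G'b$,
\[
\norm{\epsilon G'[P,B]G'^*}_2^2=\epsilon^2\norm{g'_xw^*+w(g'_x)^*}_2^2
=2p'_xm'_x+2\re\bigl[(\epsilon\langle g'_x,w\rangle)^2\bigr].
\]
The number $\langle g'_x,w\rangle=\delta_x^\top G'^*G'b$ is real, so the right side is at least $2p'_xm'_x$. On the other hand,
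\[
\lambda[P,B]=(R'-R)-[H',B'-B].
\]
Therefore
\[
\lambda^2p'_xm'_x\leq\norm{\epsilon G'(R'-R)G'^*}_2^2+\norm{\epsilon G'[H',B'-B]G'^*}_2^2 .
\]
Integrate, using \eqref{eq_int} for the first term and Lemma \ref{lem_comm} for the second.
\end{proof}

We also need to return from $H'$ to $H$.

\begin{prop}\label{prop_back}
If $B$ is real antisymmetric, then for every $E$
\[
q_x\leq2\norm{B}\,\abs{1+\lambda G_{xx}}\,(p'_xm'_x)^{1/2}+\frac3\epsilon\norm{Rg_x}^2 .
\]
\end{prop}

\begin{proof}
The resolvent identity reads $G=G'+\lambda g'_xg_x^\top$. It gives $g_x=(1+\lambda G_{xx})g'_x$. Since $\abs{1+\lambda G_{xx}}\geq\abs{\lambda}p_x$, we get
\begin{equation}\label{eq_pp}
p_x=\abs{1+\lambda G_{xx}}^2p'_x,\qquad\abs{\lambda}(p_xp'_x)^{1/2}\leq1 .
\end{equation}
Next, $BG-GB=GRG$. Put $b=B\delta_x$. As $G$ is symmetric and $B$ is antisymmetric, the $(x,x)$ entry of this identity is $-2g_x^\top b=g_x^\top Rg_x$. Hence
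\[
Bg_x=Gb+GRg_x=G'b-\tfrac\lambda2\,(g_x^\top Rg_x)\,g'_x+GRg_x .
\]
Let $r=\epsilon^{-1/2}\norm{Rg_x}$. Taking norms and using \eqref{eq_pp}, we obtain $\sqrt{q_x}\leq\sqrt{m'_x}+\frac32r$. Multiply by $\sqrt{q_x}$ and use $q_x\leq\norm{B}^2p_x$. This gives
\[
q_x\leq\norm{B}(p_xm'_x)^{1/2}+\tfrac12q_x+\tfrac98r^2 .
\]
The first formula in \eqref{eq_pp} completes the proof.
\end{proof}

\section{Averaging the current}\label{sec_av}

From now on $\Lambda$ is a finite graph with $N$ vertices, each of degree at most $D$. We assume the following.
\begin{itemize}
\item[(a)] $H=A+V$. The matrix $A$ is deterministic, real and symmetric, with $\abs{A_{xy}}\leq1$, and $A_{xy}=0$ unless $x$ and $y$ are neighbors.
\item[(b)] $V$ is diagonal with independent real entries, $\abs{V_x}\leq K$ and $\operatorname{Var}V_x\geq\varrho>0$.
\item[(c)] $X$ is multiplication by a deterministic integer valued function, with $\abs{X(x)-X(y)}\leq1$ for neighbors $x,y$.
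\end{itemize}
The letter $C$ denotes constants that depend only on $D$, $K$ and $\varrho$. The matrix $J=[X,H]=[X,A]$ is deterministic, real and antisymmetric, and $\norm{J}\leq D$.

Let $\cK$ be the Hilbert space of matrix valued functions of $V$, with norm
\[
\norm{Y}_\cK^2=N^{-1}\,\E\norm{Y}_2^2 .
\]
The operator $\cL Y=[H,Y]$ is bounded and self-adjoint on $\cK$. Let $\sigma_\Lambda$ be its spectral measure for the vector $J$, and put
\[
F(\eta)=\int\frac{\eta^2}{\eta^2+\omega^2}\,\ud\sigma_\Lambda(\omega).
\]

\begin{theorem}\label{thm_graph}
Under {\rm(a)--(c)}, $F(\eta)\leq C(\log\frac1\eta)^{-2/9}$ for $0<\eta\leq\frac12$.
\end{theorem}

The proof is completed in Sec.~\ref{sec_main}. We begin with the time average
\begin{equation}\label{eq_Jeta}
J_\eta=\eta^2(\eta^2+\cL^2)^{-1}J=\frac\eta2\int_\R e^{-\eta\abs{t}}\,e^{itH}Je^{-itH}\,\ud t .
\end{equation}
It is real and antisymmetric, because $\cL^2$ preserves such matrices. Writing $F=F(\eta)$, we read off from \eqref{eq_Jeta} that
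\begin{equation}\label{eq_Jbounds}
\norm{J_\eta}\leq D,\qquad\langle J,J_\eta\rangle_\cK=F,\qquad\norm{J_\eta}_\cK^2\leq F,\qquad\norm{\cL J_\eta}_\cK^2\leq\eta^2F .
\end{equation}

Let $\E_x$ denote the average over $V_x$ alone, and let $\Delta_x=1-\E_x$. The $\Delta_x$ are commuting orthogonal projections. We measure the dependence of $Y\in\cK$ on the potential by
\[
\cE(Y)=\sum_{x\in\Lambda}\norm{\Delta_xY}_\cK^2 .
\]
If $Y^{(x)}$ is obtained from $Y$ by replacing $V_x$ with an independent copy, then
\begin{equation}\label{eq_resample}
\sum_x\norm{Y^{(x)}-Y}_\cK^2=2\,\cE(Y),
\end{equation}
where the expectation on the left includes the copy. A partial average of $J_\eta$ over the potential makes $\cE$ small without destroying the approximate conservation.

\begin{prop}\label{prop_B}
Let $0<\eta\leq\frac1{16}$ and $n=\log\frac1\eta$. There are $s\in[\eta^{1/2},\eta^{1/4}]$ and a real antisymmetric $B\in\cK$, with $\norm{B}\leq D$ and $\langle J,B\rangle_\cK=F$, such that $B$ and $R=[H,B]$ satisfy
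\[
\norm{R}_\cK^2\leq Cs^2F,\qquad\cE(B)\leq\frac{2F}{sn},\qquad\cE(R)\leq\frac{CsF}{n}.
\]
\end{prop}

\begin{proof}
We use the noise operator $T_s=\prod_x(1-s\Delta_x)$, $0\leq s\leq1$; see \cite[Ch.~8]{OD}. It is self-adjoint, it fixes $J$, and it is a convex combination of conditional expectations. So for every $s$ the matrix $B=T_sJ_\eta$ is real antisymmetric, with
\[
\norm{B}\leq D,\qquad\langle J,B\rangle_\cK=F,\qquad\norm{B}_\cK^2\leq F .
\]

Write $Y=\sum_kY_k$, where $Y_k$ lies in the eigenspace of $\sum_x\Delta_x$ with eigenvalue $k$. Then $\cE(T_sY)=\sum_kk(1-s)^{2k}\norm{Y_k}_\cK^2$. Consequently,
\begin{equation}\label{eq_noise}
\cE(T_sY)\leq\frac1s\norm{Y}_\cK^2,\qquad\int_0^1\cE(T_sY)\,\ud s\leq\frac12\norm{Y}_\cK^2 .
\end{equation}
The integral of $\ud s/s$ over $[\eta^{1/2},\eta^{1/4}]$ equals $n/4$. Hence some $s$ in this interval satisfies $s\,\cE(T_sJ_\eta)\leq2F/n$. Fix this $s$, and note that $s\leq\frac12$.

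To estimate $R$ we commute $T_s$ with $\cL$. On scalar functions of the potential, multiplication by $V_x$ commutes with $\Delta_y$ for $y\neq x$. Thus
\[
V_xT_s-T_sV_x=s\,C_xT_s,\qquad C_x=-[V_x,\Delta_x](1-s\Delta_x)^{-1}.
\]
The operator $C_x$ has norm at most $4K$ on $L^2$ and commutes with $\Delta_y$ for $y\neq x$. Now $T_s$ commutes with $[A,\cdot\,]$, and $[V,Y]_{xy}=(V_x-V_y)Y_{xy}$. It follows that
\[
R=T_s\cL J_\eta+s\,\cC B,\qquad(\cC B)_{xy}=(C_x-C_y)B_{xy}.
\]
In the entry $(x,y)$, all the projections other than $\Delta_x$ and $\Delta_y$ commute with $C_x-C_y$. Therefore
\[
\norm{\cC B}_\cK\leq8K\norm{B}_\cK,\qquad\cE(\cC B)\leq64K^2\bigl(\cE(B)+2\norm{B}_\cK^2\bigr).
\]
Together with \eqref{eq_Jbounds} and \eqref{eq_noise}, this gives $\norm{R}_\cK\leq(\eta+8Ks)\sqrt F$ and
\[
\cE(R)\leq CsF\Bigl(\frac{\eta^2}{s^2}+\frac1n+s\Bigr).
\]
Finally, $\eta\leq s$, and both $\eta^2/s^2$ and $s$ are at most $\eta^{1/4}\leq4/n$.
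\end{proof}

\section{Currents through resonant sites}\label{sec_cut}

Proposition \ref{prop_back} is of no use where $\abs{G_{xx}}$ is large. By \eqref{eq_weak}, at a typical energy only a few sites are resonant in this sense. We show that they cannot carry much of the current. The reason is that the total current through a cut is a bounded operator at each energy, and a few sites account for a part of it of small rank. The statement is deterministic.

\begin{prop}\label{prop_cut}
Let $B$ be any matrix and let $\epsilon,\tau>0$. With $R$ and $q_x$ as in \eqref{eq_defs},
\[
\abs{\tr BJ}\leq\frac{CN\norm{B}}{\tau}
+C\Bigl(N\sum_x\int_{\{\abs{G_{xx}}\leq\tau\}}q_x\,\ud E\Bigr)^{1/2}
+\frac{\norm{R}_2\norm{J}_2}{2\epsilon}.
\]
\end{prop}

\begin{proof}
Work first in an orthonormal eigenbasis of $H$, with eigenvalues $E_j$. By the residue theorem, the matrix $\widetilde B=\pi^{-1}\int\epsilon G^*BG\,\ud E$ has entries
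\[
\widetilde B_{jk}=\frac{2i\epsilon}{E_j-E_k+2i\epsilon}\,B_{jk}.
\]
Hence $\norm{B-\widetilde B}_2\leq\norm{R}_2/(2\epsilon)$, and
\begin{equation}\label{eq_resolve}
\abs{\tr BJ}\leq\frac1\pi\int\abs{\tr(B\,\epsilon GJG^*)}\,\ud E+\frac{\norm{R}_2\norm{J}_2}{2\epsilon}.
\end{equation}

Fix $E$. For $c\in\Z$ let $\chi_c$ be the indicator of $\{X\geq c\}$. Let $\Gamma_c$ be the set of ordered pairs of neighbors $(x,y)$ with $\{X(x),X(y)\}=\{c-1,c\}$. By (c), $J=\sum_c[\chi_c,H]$. Thus $\epsilon GJG^*=\sum_cY_c$, where
\[
Y_c=\epsilon G[\chi_c,H]G^*=\epsilon\sum_{(x,y)\in\Gamma_c}J_{xy}\,g_xg_y^* .
\]
Lemma \ref{lem_comm} gives $\norm{Y_c}\leq4$.

Let $Z=\{x:\abs{G_{xx}}>\tau\}$. Split $Y_c=Y_c^0+Y_c^1$, where $Y_c^0$ collects the pairs with a point in $Z$. If there are $n_c$ such pairs, the orthogonal projection $\Pi$ onto $(\ker Y_c^0)^\perp$ has rank at most $n_c$. We have $Y_c=Y_c\Pi+Y_c^1(1-\Pi)$. Estimating the trace norm of $BY_c^1$ term by term, we find
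\[
\abs{\tr BY_c}\leq4\norm{B}\,n_c+\sum_{(x,y)\in\Gamma_c,\ x\notin Z}(q_xp_y)^{1/2}.
\]
The sets $\Gamma_c$ are disjoint, so $\sum_cn_c\leq2D\,\#Z$. Therefore
\[
\abs{\tr(B\,\epsilon GJG^*)}\leq8D\norm{B}\,\#Z+D\Bigl(\sum_{x\notin Z}q_x\Bigr)^{1/2}\Bigl(\sum_yp_y\Bigr)^{1/2}.
\]
Insert this in \eqref{eq_resolve}. For the first term use $\int\#Z\,\ud E\leq C_0N/\tau$, which follows from \eqref{eq_weak}. For the second use the Cauchy--Schwarz inequality and \eqref{eq_int}.
\end{proof}

\section{Proof of the main theorem (Theorem \ref{thm_main})}\label{sec_main}

We first prove Theorem \ref{thm_graph} and then let the graph grow to $\Z^d$.

\subsection*{Step 1. Finite graphs}
Since $F\leq D^2$, we may assume $\eta\leq\frac1{16}$. Take $n$, $s$, $B$ and $R$ from Proposition \ref{prop_B}, and set
\[
\epsilon=n^{1/9}s,\qquad\tau=n^{2/9},\qquad
S=\frac1N\,\E\sum_x\int_{\{\abs{G_{xx}}\leq\tau\}}q_x\,\ud E .
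\]
As $F=-N^{-1}\E\tr BJ$, Proposition \ref{prop_cut} gives
\begin{equation}\label{eq_FS}
F\leq C\bigl(n^{-2/9}+S^{1/2}+n^{-1/9}F^{1/2}\bigr).
\end{equation}

We now estimate $S$. Let $I=[-D-K-1,D+K+1]$. Outside $I$ the distance from $E$ to the spectrum of $H$ is at least one. So $\int_{\R\setminus I}q_x\,\ud E\leq D^2\int_{\R\setminus I}p_x\,\ud E\leq2D^2\epsilon$.

Let $I_x=\{E\in I:\abs{G_{xx}}\leq\tau\}$. Let $V'_x$ be an independent copy of $V_x$. We apply Sec.~\ref{sec_rank} with
\[
\lambda=V'_x-V_x,\qquad B'=B^{(x)},\qquad R'=R^{(x)}.
\]
Put $a_x=\lambda^2\int p'_xm'_x\,\ud E$. By Proposition \ref{prop_two}, \eqref{eq_resample} and Proposition \ref{prop_B},
\begin{equation}\label{eq_a}
\frac1N\,\E\sum_xa_x\leq C\bigl(\epsilon\,\cE(B)+\epsilon^{-1}\cE(R)\bigr)\leq Cn^{-8/9}F .
\end{equation}
By \eqref{eq_weak}, $\int_{I_x}\abs{G_{xx}}^2\,\ud E\leq2C_0\tau$. Since $\abs{\lambda}\leq2K$ and $\tau\geq1$, it follows that $\int_{I_x}\abs{1+\lambda G_{xx}}^2\,\ud E\leq C\tau$. Multiply the inequality of Proposition \ref{prop_back} by $\lambda^2$ and integrate over $I_x$. The Cauchy--Schwarz inequality gives
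\[
\lambda^2\int_{I_x}q_x\,\ud E\leq C(\tau a_x)^{1/2}+\frac C\epsilon\int\norm{Rg_x}^2\,\ud E .
\]
The integral on the left does not depend on $V'_x$, and the average of $\lambda^2$ over $V'_x$ is at least $\varrho$. This is the only place where we use that the potential is not constant. Also, by \eqref{eq_int},
\[
\sum_x\int\norm{Rg_x}^2\,\ud E=\frac\pi\epsilon\norm{R}_2^2 .
\]
We sum over $x$ and take expectations. Using Jensen's inequality and \eqref{eq_a}, we arrive at
\[
S\leq C\bigl((\tau n^{-8/9}F)^{1/2}+\epsilon^{-2}\norm{R}_\cK^2+\epsilon\bigr)
\leq C\bigl(n^{-1/3}F^{1/2}+n^{-2/9}F+n^{-4/9}\bigr).
\]
In the last term we used $\epsilon\leq n^{1/9}e^{-n/4}$. Put $f=n^{2/9}F$. Then \eqref{eq_FS} becomes
\[
f\leq C\bigl(1+f^{1/4}+f^{1/2}\bigr).
\]
Hence $f\leq C$, which proves Theorem \ref{thm_graph}.

\subsection*{Step 2. The lattice}
Let $\Lambda\subset\Z^d$ be a cube, let $H_\Lambda$ be the restriction of \eqref{eq_H} to it, and let $X(x)=x_1$. Assumptions (a)--(c) hold with constants that depend only on $d$ and $\nu$.

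Fix $t$. The power series of the exponential shows that $\norm{(e^{-itH_\Lambda}-e^{-itH})\delta_x}\to0$ as the distance from $x$ to the complement of $\Lambda$ tends to infinity, uniformly in $V$. By translation invariance, the Fourier transform of $\sigma_\Lambda$ therefore converges to \eqref{eq_sigma} as $\Lambda\uparrow\Z^d$. So $\sigma_\Lambda\to\sigma$ weakly, and
\[
\sigma([-\eta,\eta])\leq2\int\frac{\eta^2}{\eta^2+\omega^2}\,\ud\sigma(\omega)\leq C\bigl(\log\tfrac1\eta\bigr)^{-2/9}.
\]
This is \eqref{eq_main1}.

In the cube, $e^{itH_\Lambda}Xe^{-itH_\Lambda}-X=-i\int_0^te^{iu\cL}J\,\ud u$. Taking the squared norm in $\cK$, we get
\[
\frac1N\,\E\sum_{x,y\in\Lambda}(y_1-x_1)^2\abs{\langle\delta_y,e^{-itH_\Lambda}\delta_x\rangle}^2
=\int\frac{2-2\cos\omega t}{\omega^2}\,\ud\sigma_\Lambda(\omega)\leq5t^2F(1/t).
\]
Here we used $\min\{t^2,4\omega^{-2}\}\leq5t^2/(1+t^2\omega^2)$. Keep only the terms with $\abs{y-x}\leq r$, let $\Lambda\uparrow\Z^d$, and then let $r\to\infty$. By Theorem \ref{thm_graph} this gives \eqref{eq_main2} with $x_1^2$ in place of $\abs{x}^2$. The other coordinates are treated in the same way. \qed

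\section{Lyapunov exponents (proof of Theorem \ref{thm_lyap})}\label{sec_lyap}

We count small exponents with the imaginary vector potential of Hatano and Nelson \cite{HN} and Jensen's formula, as in the work of Molinari \cite{Mo2}. We use two known results.
\begin{itemize}
\item[(i)] (Kahan \cite{Ka}.) If $H$ is a Hermitian and $M$ an arbitrary $N\times N$ matrix, their eigenvalues $E_j$ and $\zeta_j$ can be ordered so that $\sum_j\abs{\zeta_j-E_j}^2\leq2\norm{M-H}_2^2$.
\item[(ii)] (Aoun and Sert \cite{AS}.) For a product of $L$ independent invertible matrices with a common law supported in a compact subset of the general linear group, $L^{-1}$ times the logarithm of the spectral radius converges almost surely to the top Lyapunov exponent.
\end{itemize}

Let $\ud\mu(E)=\pi^{-1}(1+E^2)^{-1}\ud E$ and $U(M)=\int\log\abs{\det(M-E)}\,\ud\mu(E)$. By Poisson's formula,
\[
U(M)=\sum_j\log\bigl|\re\zeta_j+i(1+\abs{\im\zeta_j})\bigr| .
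\]
Each summand is a $1$-Lipschitz function of $\zeta_j$. So (i) gives
\begin{equation}\label{eq_U}
\abs{U(M)-U(H)}\leq\sqrt{2N}\,\norm{M-H}_2 .
\end{equation}

Let $\Lambda=\{1,\dots,L\}\times Q$ with $L\geq3$, so that $N=LW$. Let $H$ now denote the restriction of \eqref{eq_H} to $\Lambda$, and let $X(x)=x_1$. For $w\in\mathbb C$ define
\[
(H_w\psi)(k)=e^{w}\psi(k-1)+e^{-w}\psi(k+1)+H^{[k]}\psi(k),\qquad k\in\Z/L\Z,
\]
where $\psi(k)\in\mathbb C^Q$ and $H^{[k]}$ is the restriction of $H$ to $\{k\}\times Q$. Let $\Phi(E)$ be the transfer matrix of the wire across these $L$ layers. It is symplectic, so its eigenvalues have moduli $e^{\pm L\ell_j}$ with $\ell_1\geq\dots\geq\ell_W\geq0$. The determinant formula for block tridiagonal matrices \cite{Mo1} states that
\[
\abs{\det(H_w-E)}=\abs{e^{wLW}}\,\abs{\det(\Phi(E)-e^{-wL})}.
\]
Hence, for $h\geq0$, Jensen's formula gives
\[
\frac1{2\pi}\int_0^{2\pi}\log\abs{\det(H_{h+i\theta/L}-E)}\,\ud\theta=L\sum_{j=1}^W\max\{\ell_j,h\}.
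\]
Subtracting the case $h=0$ and integrating over $E$, we obtain
\begin{equation}\label{eq_jensen}
L\int\sum_j(h-\ell_j)_+\,\ud\mu=\frac1{2\pi}\int_0^{2\pi}\bigl(U(H_{h+i\theta/L})-U(H_{i\theta/L})\bigr)\,\ud\theta .
\end{equation}

We may assume that $h$ is small. Write $O_2(a)$ for a matrix of Hilbert--Schmidt norm at most $Ca\sqrt N$. Only $2W$ matrix entries join the two ends of the wire, so
\[
H_{i\theta/L}=H+O_2(L^{-1/2}),\qquad H_{h+i\theta/L}=H+hJ+O_2(h^2+L^{-1/2}).
\]
Let $\eta=h^{1/4}$ and
\[
Y=\cL(\eta^2+\cL^2)^{-1}J=\int_0^\infty e^{-\eta t}\sin(t\cL)J\,\ud t .
\]
Then $[H,Y]=J-J_\eta$ and $\norm{Y}\leq2d/\eta$. Expanding the exponentials gives
\[
e^{hY}H_{h+i\theta/L}\,e^{-hY}=H+hJ_\eta+O_2(h^{3/2}+L^{-1/2}).
\]
The functional $U$ is invariant under conjugation. So \eqref{eq_U}, \eqref{eq_jensen} and \eqref{eq_Jbounds} yield
\[
\frac1W\,\E\int\sum_j(h-\ell_j)_+\,\ud\mu\leq C\bigl(hF(\eta)^{1/2}+h^{3/2}+L^{-1/2}\bigr).
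\]

Theorem \ref{thm_graph} bounds $F(\eta)^{1/2}$ by $C(\log\frac1h)^{-1/9}$, uniformly in $L$ and $Q$. By (ii), applied to the exterior powers of $\Phi(E)$, for each $E$ we have $\ell_j\to\gamma_j(E)$ almost surely as $L\to\infty$. Bounded convergence now gives
\[
\frac1W\int\sum_j\bigl(h-\gamma_j(E)\bigr)_+\,\ud\mu(E)\leq Ch\bigl(\log\tfrac1h\bigr)^{-1/9}.
\]
Every exponent with $\gamma_j(E)\leq h/2$ contributes at least $h/2$ to the sum. Replacing $h$ by $2h$ proves Theorem \ref{thm_lyap}. \qed

\end{document}
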